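\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\hfill\mbox{\rule{1.2mm}{3mm}}\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\Vh}{\widehat V}
\newcommand{\sff}{\mathsf f}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfh}{\mathsf h}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\KH}{KH}
\DeclareMathOperator{\Ab}{Ab}
\DeclareMathOperator{\IC}{IC}
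\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{The $P=W$ identity for doubly periodic monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mochizuki's correspondence between doubly periodic monopoles and parabolic $q$-difference modules is a version of non-abelian Hodge theory. We prove the $P=W$ identity in this theory, for smooth monopoles of any rank with generic masses. For each primitive period $\gamma$, the weight filtration of the moduli space of $q$-difference modules defined by $\gamma$ equals the perverse filtration of the spectral fibration defined by scattering along $\gamma$. Moreover, the cohomology of this integrable system carries an action of $\mathfrak{sl}_3$ which exchanges its own perverse and weight filtrations.
\end{abstract}

\section{Introduction}

In \cite{Mo}, Mochizuki proved that doubly periodic monopoles correspond to parabolic $q$-difference modules, where $q$ depends on a twistor parameter. His aim was a non-abelian Hodge theory for $q$-difference modules. In the classical theory, the two sides are tied together topologically by the $P=W$ identity \cite{dCHM}: the weight filtration of the character variety is the perverse filtration of the Hitchin fibration. In this paper, we formulate such an identity for doubly periodic monopoles, and we prove it in every rank.

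\subsection{Monopoles with prescribed asymptotics}

Let $\Gamma\subset\R^2$ be a lattice of covolume $\Vol$, and set $M:=\R_r\times(\R^2/\Gamma)$. A monopole on $M$ is a Hermitian bundle $(E,h)$ with a unitary connection $\nabla$ and an anti-Hermitian endomorphism $\phi$ such that $F(\nabla)=\ast\nabla\phi$.

We fix a finite set $I=I_0\sqcup I_\infty$, and put $\varepsilon_i=1$ on $I_0$ and $\varepsilon_i=-1$ on $I_\infty$. For each $i\in I$ we fix coprime integers $k_i>0$ and $\ell_i$, and a mass $m_i\in\R$. Set $\omega_i:=\ell_i/k_i$. Let $E_i$ be a monopole of rank $k_i$ with Higgs field
\[
\phi_i=\ii\,\bigl(m_i+2\pi\varepsilon_i\omega_i r/\Vol\bigr)\id,
\]
whose connection is pulled back from an irreducible connection on $\R^2/\Gamma$ with constant central curvature. Its holonomy is arbitrary, but fixed. Let $E^\flat$ denote $\bigoplus_{I_0}E_i$ on $\{r\le-1\}$ and $\bigoplus_{I_\infty}E_i$ on $\{r\ge1\}$.

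Let $\Mon$ be the set of isomorphism classes of monopoles on $M$ which are asymptotic to $E^\flat$. This means that, under a unitary isomorphism on $\{|r|\geq 1\}$, the differences $\nabla-\nabla^\flat$, $\phi-\phi^\flat$ and all their derivatives are $O(e^{-\delta|r|})$ for some $\delta>0$. We assume $\Mon\neq\emptyset$. Then both ends have the same rank $n$, and $\sum\ell_i=\sum\varepsilon_ik_im_i=0$. We assume that the masses are generic:
\begin{itemize}
\item $m_i\ne m_j$ if $i\neq j$ belong to the same $I_\nu$ and $\omega_i=\omega_j$.
\item $\sum_{i\in J}\varepsilon_ik_im_i\ne0$ for any $\emptyset\ne J\subsetneq I$.
\end{itemize}
Let $\Delta$ be the convex lattice polygon whose primitive boundary segments are the vectors $(\varepsilon_ik_i,\ell_i)$. It is the Newton polygon of Cherkis and Ward \cite{CW}. Up to $\mathrm{GL}_2(\Z)$, every lattice polygon is of this form. Let $g$ be the number of its interior lattice points. We assume $g\ge1$.

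\subsection{Two filtrations}
\label{ss;two}

\subsubsection{$q$-difference modules and weight filtrations}

Let $\gamma\in\Gamma$ be primitive, and take $u\in\R^2$ with $\det(\gamma,u)=\Vol$. Choose $v\in\Gamma$ such that $(\gamma,v)$ is a positively oriented basis, and write $v=u+\tau\gamma$. We describe points of $\R^2$ as $\theta\gamma+tu$, and set
\[
y:=\exp\bigl(2\pi(|u|\,r/\Vol+\ii\,\theta)\bigr),\qquad q:=\exp(2\pi\ii\,\tau).
\]
Then $M$ is the quotient of $\C_y^\ast\times\R_t$ by $(y,t)\mapsto(qy,t+1)$. For a monopole, $\partial_t:=\nabla_u-\ii|u|\phi$ commutes with the Cauchy--Riemann operator in the plane orthogonal to $u$. Sections on $\C^\ast\times\R$ killed by both are called mini-holomorphic. Those of polynomial growth in $y^{\pm1}$ form a $\C[y^{\pm1}]$-module $V$. The translation by $v$ makes $V$ a $q$-difference module, and the growth orders give it a parabolic structure.

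This is the construction of \cite{Mo} for $\mu_1=\gamma$ and a twistor parameter $\lambda$ with $|\lambda|=1$ and $u\parallel\ii\lambda$. We shall see that it gives a bijection
\[
\KH_{\gamma,u}:\Mon\longrightarrow X_{\gamma,u}
\]
onto an algebraic moduli space of parabolic $q$-difference modules. Let $W^\gamma$ denote the weight filtration of $H^\ast(X_{\gamma,u},\Q)$.

\subsubsection{Spectral curves and perverse filtrations}

The construction excludes the twistor parameters for which $u\parallel\gamma$. They play the role of the Dolbeault points $\lambda=0,\infty$ of the classical theory. To describe them, take a positive basis $(\gamma',\gamma)$. For $X_{\gamma',\gamma}$ we have $q=1$, and the difference operator $\Phi$ is the scattering map along $\gamma$. The polynomial $\det(x-\Phi(y))$ has Newton polygon $\Delta$ and fixed boundary terms, and it does not depend on $\gamma'$. Its interior coefficients define a proper map
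\[
\pi_\gamma:\Mon\longrightarrow\C^g.
\]
This is the spectral fibration of \cite{CW}. It is a relative compactified Jacobian of the kind which underlies the cluster integrable systems of \cite{GK}. Let $P^\gamma$ denote its perverse filtration, normalized as in \S\ref{ss;jac}.

\subsection{Main results}

\begin{thm}
\label{thm;main}
All the bijections $\KH_{\gamma,u}$ induce the same topology on $\Mon$, and the filtration $W^\gamma$ of $H^\ast(\Mon,\Q)$ is independent of $u$. For any primitive $\gamma\in\Gamma$ and any $k$,
\[
P^\gamma_kH^\ast(\Mon,\Q)=W^\gamma_{2k}H^\ast(\Mon,\Q)=W^\gamma_{2k+1}H^\ast(\Mon,\Q).
\]
\end{thm}

For a positive basis $(\gamma,v)$, the variety $X=X_{\gamma,v}$ carries both $W=W^\gamma$ and $P=P^v$. Unlike a Hitchin moduli space, it does not have pure cohomology. We obtain the following symmetry.

\begin{thm}
\label{thm;sl3}
There exists an action of $\mathfrak{sl}_3$ on $H^\ast(X,\C)$ whose Cartan subalgebra splits both $W$ and $P$. The cup product with the holomorphic symplectic form is a root vector. For any $i,j,d$,
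\[
\dim\Gr^P_i\Gr^W_{2j}H^d(X)=\dim\Gr^P_j\Gr^W_{2i}H^d(X).
\]
\end{thm}

Monopoles with Dirac singularities, and non-generic masses, are not treated in this paper.

\subsection{Related works}

The classical $P=W$ conjecture was proved in \cite{MS,HMMS,MSY}, and extended to reductive groups in \cite{Su}. The proofs for $\mathrm{GL}_n$ use the generation of the cohomology by tautological classes. We do not know such a generation theorem for $\Mon$, and we do not use one. Triples of type $\mathfrak{sl}_2$ are used to compare filtrations in \cite{HMMS,Su}, and in \cite{HLSY} for compact hyperk\"ahler manifolds. Identities of type $P=W$ for some log Calabi--Yau surfaces and cluster varieties are found in \cite{Z1,Z2,HKP}. The case $g=1$ of Theorem \ref{thm;main} is close to those results. To our knowledge, the identity for $q$-difference modules has not been stated before.

Our stratification is modelled on those of Deodhar \cite{Deo} and Mellit \cite{Me}, and the deduction of the curious hard Lefschetz theorem from it follows \cite{Me}. For $q=1$, a decomposition by rulings on the two-torus was constructed by Graber, Hu and Zaslow \cite{GHZ} in terms of microlocal sheaves. Schnell \cite{Sc} found an action of $\mathfrak{sl}_3$ on the graded de Rham complexes of a Lagrangian fibration, which suggested the form of Theorem \ref{thm;sl3}.

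\subsection{Outline of the proof}

There are two elementary moves of a basis $(\gamma,v)$. The move to $(\gamma+v,v)$ acts on $X$ by the tensor product with a transcendental line bundle. Its logarithm $N$ lowers $P$ (\S\ref{sec;q=1}). The move to $(\gamma,v+\gamma)$ makes $q$ go once around the unit circle. The logarithm $N'$ of this monodromy lowers $W$ (\S\ref{sec;moduli}). In \S\ref{sec;KH} we prove that the Kobayashi--Hitchin correspondence is continuous, so that all the moves act on the one space $H^\ast(\Mon)$. In \S\ref{sec;proof} we deduce $e^{N'}P=e^NW$ from two hard Lefschetz theorems and from the compatibility of the moves. This equality is $P^{\gamma+v}=W^{\gamma+v}$.

\section{Moduli spaces of parabolic $q$-difference modules}
\label{sec;moduli}

\subsection{Types and reweighting}

Set $y_0:=y$ and $y_\infty:=y^{-1}$. A $q$-difference module is a free $\C[y^{\pm1}]$-module $V$ of rank $n$ with a $\C$-linear bijection $\Phi$ such that $\Phi y=qy\Phi$. Put $\Vh_\nu:=V\otimes\C(\!(y_\nu)\!)$ for $\nu=0,\infty$. A parabolic structure is a pair of good filtered bundles $\cP_\ast\Vh_\nu$ as in \cite[\S1.2]{Mo}. Thus $\cP_{a-1}=y_\nu\cP_a$, the filtration is split by the slope decomposition, and $\Phi\cP_a\Vh_{\nu,\omega}=\cP_{a+\omega}\Vh_{\nu,\omega}$.

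Let $\alpha\in\R^I$ and $c\in(\C^\ast)^I$. A parabolic module has {\em type} $(\alpha,c)$ if $\Gr^{\cP}\Vh_\nu=\bigoplus_{i\in I_\nu}\mathsf G_i$ as graded modules over $y_\nu^{\pm1}$ and $\Phi^{\pm1}$, where the following holds.
\begin{itemize}
\item $\mathsf G_i$ lies in the part of slope $\omega_i$. It is one-dimensional in each degree in $\alpha_i+k_i^{-1}\Z$, and zero in the other degrees.
\item $y_\nu^{\ell_i}\Phi^{k_i}$ acts on the part of $\mathsf G_i$ of degree $\alpha_i$ by $c_i$.
\end{itemize}
Each $\mathsf G_i$ is a simple graded module. Adding $1/k_i$ to $\alpha_i$ and multiplying $c_i$ by a suitable power of $q$ describes the same objects.

We say that $c$ is non-resonant if $c_i/c_j\notin q^{\Z}$ whenever $i\neq j$ belong to the same end and have the same slope. Then the generalized eigenspaces of $y_\nu^{\ell_i}\Phi^{k_i}$ on the quotients $\cP_a/\cP_{a-N}$ of each slope part define a canonical decomposition $\Vh_\nu=\bigoplus\Vh_i$, which splits the filtration. We call the $\Vh_i$ the {\em legs}. A good filtration on a leg is unique up to a shift. Indeed, after a shift, the identity induces a non-zero map between the two simple graded modules. By shifting the filtration of $\Vh_i$ by $\alpha_i'-\alpha_i$, we identify the objects of type $(\alpha,c)$ with those of type $(\alpha',c)$. We call this {\em reweighting}.

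\subsection{Arrangements of lattices}

For $i\in I_\nu$, the lines $a=\alpha_i+\omega_it+j/k_i$ $(j\in\Z)$ in the $(t,a)$-plane are called the strands of $i$. We call $\alpha$ generic if, at each end, the strands are distinct, no three meet, no two meet on $t=0$, and none contains $(0,0)$.

For generic $\alpha$, let $\mathfrak X^\alpha$ be the algebraic stack of the following data: a number $q\in\C^\ast$, a $q$-difference module $V$, and a lattice of $\Vh_\nu$ for each region of the complement of the strands. We impose three conditions.
\begin{itemize}
\item Passing upward through a strand enlarges the lattice by length one.
\item At a crossing, let $Q$ be the quotient of the top lattice by the bottom one. The left and right lattices define distinct lines $Q_-,Q_+\subset Q$.
\item The translations by $(0,-1)$ and $(-1,0)$ correspond to $y_\nu$ and $\Phi$.
\end{itemize}
By the isomorphisms $Q_\mp\simeq Q/Q_\pm$, each strand carries a one-dimensional space. The operators $y_\nu^{\ell_i}\Phi^{k_i}$ on these spaces define invertible functions $c_i$ on $\mathfrak X^\alpha$. A parabolic module of type $(\alpha,c)$ gives a point of $\mathfrak X^\alpha$, with the lattices
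\begin{equation}
\label{eq;Pt}
\cP^t_a:=\bigoplus\nolimits_\omega\cP_{a-\omega t}\Vh_{\nu,\omega}.
\end{equation}

\begin{lem}
\label{lem;split}
For any $\C$-algebra $R$, the lattices of any $R$-point of $\mathfrak X^\alpha$ have the form {\rm(\ref{eq;Pt})} for a unique $\Phi$-invariant decomposition over $R(\!(y_\nu)\!)$.
\end{lem}
\pf
Sweeping the plane from $t=-L$ to $t=L$, we obtain a sequence of complete lattice chains. Consecutive chains are in the relative position of a simple reflection of the affine symmetric group. Two lines cross at most once, so the resulting word is reduced. By the Bruhat decomposition, locally on $\operatorname{Spec}R$, there is one basis which splits all these chains. Each basis vector follows a strand, and hence it has a slope.

Two such bases differ by a matrix which preserves $\cP^t_\ast$ for all $|t|\le L$. Its entries between different slopes vanish to an order which tends to infinity with $L$. Therefore the spans of the basis vectors of slope $\omega$ converge $y_\nu$-adically as $L\to\infty$, and the limits are independent of the choices. They give the required decomposition.
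\qed

Thus $\mathfrak X^\alpha$ is the moduli stack of the parabolic modules with weights $\alpha$. Reweighting uses the legs only to a finite order. Hence it is an algebraic isomorphism between $\mathfrak X^\alpha$ and $\mathfrak X^{\alpha'}$ over a Zariski neighbourhood of the non-resonant parameters.

\subsection{Parameters}

We fix a generic $\alpha^0$. The lattices at $(0,0)$ extend $V$ to a vector bundle $\mathcal E$ on $\mathbb P^1$. The degree of a point of $\mathfrak X^{\alpha^0}$ means $\deg\mathcal E$.

Let $V'\subset V$ be a saturated $\Phi$-invariant submodule. Its associated graded module is $\bigoplus_{i\in J}\mathsf G_i$ for some $J\subset I$. On $\det V'$, the operator $\Phi$ is given by a monomial. Computing its coefficient at $0$ and at $\infty$, we obtain
\begin{equation}
\label{eq;wall}
\prod\nolimits_{i\in J}c_i^{\varepsilon_i}=\pm q^{N},
\end{equation}
where the sign and $N$ depend only on $J$ and the degree of $V'$. A hypersurface of the form (\ref{eq;wall}) with $\emptyset\neq J\subsetneq I$ is called a wall. For $V'=V$ of degree $0$, the equation defines a smooth connected hypersurface $\mathsf S\subset\C^\ast\times(\C^\ast)^I$. We set
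\[
S:=\bigl\{(q,c)\in\mathsf S\ \big|\ |q|=1,\ (\log|c_i|)_i\in\R_{>0}\cdot(-k_im_i)_i\bigr\},\qquad S_1:=S\cap\{q=1\}.
\]
Then $S$ is the product of a half line and a compact torus, and $q:S\to S^1$ is a fibration with the connected fibre $S_1$. By the genericity of the masses, the points of $S$ are non-resonant and lie on no wall. In particular, all objects over $S$ are irreducible.

\subsection{Stratification}

\begin{prop}
\label{prop;strata}
There exist a Zariski open subset $\mathsf S^\circ\subset\mathsf S$ containing $S$, and a separated algebraic space $\varpi:X\to\mathsf S^\circ$ of finite type, with the following properties.
\begin{itemize}
\item[(i)] For $s=(q,c)\in S$, the fibre $X_s$ is the moduli space of the objects of type $(\alpha^0,c)$ and degree $0$.
\item[(ii)] $X_s$ has a finite filtration by closed subsets with smooth strata $X_s^\rho$. Each stratum has a smooth morphism of relative dimension $b_\rho$ to a torus of dimension $e_\rho$, which induces an isomorphism on cohomology. The number $e_\rho+2b_\rho$ is independent of $\rho$.
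\item[(iii)] $R^j\varpi_!\Q$ is a variation of mixed Hodge structures of Hodge--Tate type. Its monodromy on $\Gr^W$ is trivial.
\end{itemize}
\end{prop}
\pf
The poles of $\Phi$ have bounded order. If the splitting type of $\mathcal E$ has a large gap, the subbundle above the gap is therefore $\Phi$-invariant. Hence the irreducible objects of degree $0$ lie in an open substack of finite type, defined by bounding the splitting type. Kernels of homomorphisms between its objects have bounded degree. So, outside finitely many walls, every non-zero homomorphism is injective, and then it is an isomorphism because the degrees agree. Thus the automorphisms are scalars, and the valuative criterion for separatedness holds. We define $X$ by rigidifying the scalars.

Sweep the strip $0\le t\le1$ at both ends, one $\Z$-orbit of crossings at a time. We obtain pairs of complete lattice chains $F^0,\dots,F^m$ with $\Phi F^m=F^0$. By the Birkhoff decomposition, $V$ has a basis which splits both chains of $F^j$. The isomorphism class of $(V,F^j)$ is discrete, and its automorphism group is $D\ltimes U_j$, where $D=(\C^\ast)^n$ and $U_j$ is unipotent. We stratify $X$ by the sequence $\rho$ of these classes. There are finitely many strata, and the Bruhat order gives a filtration by closed subsets.

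Consider a crossing at one end. The space $Q$ is spanned by monomial multiples $w,w'$ of two vectors of a split basis. Let $w$ be the one which is lower in the chain at the other end. There are three cases:
\[
\begin{array}{lll}
\text{(a)} & Q_-=\langle w\rangle, & Q_+=\langle w'+zw\rangle\quad(z\in\C),\\
\text{(b)} & Q_-=\langle w'\rangle, & Q_+=\langle w\rangle,\\
\text{(c)} & Q_-=\langle w'\rangle, & Q_+=\langle w'+zw\rangle\quad(z\in\C^\ast).
\end{array}
\]
In (a) and (c) we replace $w'$ by $w'+zw$. This gives a split basis for the next pair of chains, and does not change the graded lines at the other end. The dimension of $U_j$ changes by $-1$, $+1$ and $0$ in the three cases, so $\rho$ determines the case. Let $n_a,n_b,n_c$ be the numbers of crossings of each kind. Since $\Phi F^m=F^0$, we have $n_a=n_b$.

A split basis for $F^0$ and the numbers $z$ determine a split basis for $F^m$. Then $\Phi$ amounts to an element of $D\ltimes U_0$. Hence, for fixed $q$ and varying $c$, the stratum is the quotient of
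\[
\bigl((\C^\ast)^{n_c}\times D\bigr)\times\bigl(\C^{n_a}\times U_0\bigr)
\]
by the change of the first basis, that is, by $(D/\C^\ast)\ltimes U_0$. The group $D$ acts on the first factor by translations and fixes the origin of the second. The unipotent group $U_0$ preserves the invertible coordinates.

In (a) and (b), the transport along the two strands respects the chosen bases. In (c), it multiplies them by $-z$ and $z^{-1}$. Each coordinate of $D$ contributes once to a leg at $0$ and once to a leg at $\infty$. So each $c_i^{\varepsilon_i}$ is $\pm q^{N_i}$ times a monomial in the coordinates of $(\C^\ast)^{n_c}\times D$. Each coordinate occurs in exactly two of these monomials, with exponents $1$ and $-1$. The exponents thus form the incidence matrix of an oriented graph with vertex set $I$ and $n_c+n$ edges.

If the graph is disconnected, the stratum lies over a wall, which we remove. This defines $\mathsf S^\circ$. If it is connected, the invertible coordinates form a torsor over $\mathsf S$ under a connected torus of dimension $n_c+n-|I|+1$. The group $D/\C^\ast$ acts freely on it, since a stabilizer would give an automorphism of the object whose other coordinates are at the origin. The quotient is a torsor under a torus of dimension $e_\rho=n_c-|I|+2$. The stratum maps smoothly onto it, and the fibres are quotients of affine spaces by $U_0$, of dimension $b_\rho=n_a$. These fibres are acyclic. Moreover $e_\rho+2b_\rho=m-|I|+2$. This proves (ii).

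It also shows that the direct images with compact support from each stratum are constant variations of Tate type. The spectral sequence of the filtration is one of mixed Hodge modules \cite{Sa,Tu}, and (iii) follows.
\qed

\section{The case $q=1$}
\label{sec;q=1}

In this section, $s=(1,c)\in S_1$.

\subsection{Compactified Jacobians}
\label{ss;jac}

Let $Y$ be a smooth toric surface on which $\Delta$ defines a nef line bundle. Let $B$ be the affine space of the Laurent polynomials $f(x,y)$, monic of degree $n$ in $x$, which have Newton polygon $\Delta$ and whose edge polynomials have the factors $x^{k_i}y_\nu^{\ell_i}-c_i$. Its dimension is $g$. The curves $C_f\subset Y$ have arithmetic genus $g$. They meet the boundary transversally at fixed distinct points $o_i$ $(i\in I)$. They are integral, because a proper factor of $f$ would give a relation (\ref{eq;wall}). The general one is smooth, by Bertini's theorem.

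Let $x$ act on $V$ by $\Phi$. We obtain a torsion-free sheaf of rank one on the affine part of $C_f$, where $f=\det(x-\Phi)$. The leg $\Vh_i$ corresponds to the branch at $o_i$, and the lattices $\cP_{\alpha_i^0}\Vh_i$ extend the sheaf to $C_f$. By Lemma \ref{lem;split}, this works in families, and it is clearly reversible. So $X_s$ is the relative compactified Jacobian $\pi:X_s\to B$ of some degree $d_0$ \cite{AK}. The map $\pi$ is projective and flat, with integral fibres of dimension $g$ \cite{AIK}.

The variety $X_s$ is smooth. Indeed, on the blow-up of $Y$ at the $o_i$, the curves are disjoint from an anticanonical divisor. Hence $\dim\operatorname{Ext}^1(\cF,\cF)=2+(2g-2)=\dim X_s$ for any $\cF\in X_s$, and the tangent space of $X_s$ embeds into this group.

We use the support theorem \cite{Ng,MY,MiS}: if the relative compactified Jacobian of a family of integral locally planar curves over a smooth base is smooth, then
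\begin{equation}
\label{eq;support}
R\pi_\ast\Q\simeq\bigoplus\nolimits_{k=0}^{2g}\IC\bigl(\textstyle\bigwedge^kR^1\bigr)[-k].
\end{equation}
Here $R^1$ is the local system of the first cohomology groups of the smooth curves, and $\IC$ is normalized to extend the local system in degree $0$. The perverse filtration $P_k$ is given by the summands of index at most $k$. It consists of mixed Hodge substructures \cite{dCM}. Note that $P_2H^2=H^2$ and $P_0H^2=H^2(B)=0$.

Fix $o=o_{i_0}$. Let $\mathbb F$ be the universal sheaf trivialized at $o$, and set $\Theta:=-c_1(\det R\Gamma\,\mathbb F)$. It restricts to the theta class on the smooth fibres. By (\ref{eq;support}),
\begin{equation}
\label{eq;RHL}
\Theta P_k\subset P_{k+2},\qquad\Theta^k:\Gr^P_{g-k}H^\ast(X_s)\simeq\Gr^P_{g+k}H^\ast(X_s).
\end{equation}

\begin{lem}
\label{lem;flat}
The rings $H^\ast(X_s)$ and the filtrations $P$ form a local system on $S_1$.
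\end{lem}
\pf
Over a Zariski neighbourhood of $S_1$ in $\mathsf S^\circ\cap\{q=1\}$, the map $\varpi$ is smooth. So $R\varpi_\ast\Q$ is dual to $R\varpi_!\Q$ up to a shift. It is therefore locally constant, with the stalks $H^\ast(X_s)$. The decomposition (\ref{eq;support}) for the total family restricts to a decomposition for each $X_s$. By (\ref{eq;support}) for $X_s$, the restricted summands are again the intersection complexes. Their direct images with compact support are summands of local systems. Hence $P$ is flat on $H^\ast_c(X_s)$, and by duality on $H^\ast(X_s)$.
\qed

\subsection{A transcendental automorphism}
\label{ss;T}

Let $\cL$ be the holomorphic line bundle on $(\C^\ast)^2$ whose sections are the functions $\psi(\log y,x)$ satisfying
\[
\psi(\log y+2\pi\ii,x)=x^{-1}\psi(\log y,x).
\]
It is the line bundle of Deligne's symbol \cite{De2}. We give it the metric $|\psi|\,|x|^{\theta}$, where $\theta=\operatorname{Im}(\log y)/2\pi$. Its first Chern class is $\pm[\Omega]$, where $\Omega:=(2\pi\ii)^{-2}d\log x\wedge d\log y$.

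Write $(k,\ell)=(k_i,\ell_i)$. Near $o_i$, the surface $Y$ has coordinates $(z,w)$ such that $y_\nu=z^k$, $x=z^{-\ell}w$ and $w(o_i)\neq0$. The function
\[
\psi_i:=\exp\Bigl(-\frac{\varepsilon_ik}{2\pi\ii}\Bigl(\log z\log w-\frac{\ell}{2}(\log z)^2+\pi\ii\,\ell\log z\Bigr)\Bigr)
\]
is multiplied by $x^{-\varepsilon_ik}$ when $\log z$ increases by $2\pi\ii$. So it is a frame of $\cL$ on $\{z\neq0\}$. Its norm is $|z|^{-\varepsilon_ik(\arg w+\pi\ell)/2\pi}$. On any $C_f$ we have $w=w(o_i)+O(z)$. Hence this norm is comparable to $|z|^{\beta_i}$, with $\beta_i$ independent of $f$.

We extend $\cL$ across the $o_i$ by frames $z^{j_i}\psi_i$. The integers $j_i$ are chosen so that the extension $\overline\cL$ has degree $0$ on the curves. We obtain a holomorphic automorphism over $B$,
\[
T:X_s\longrightarrow X_s,\qquad\cF\longmapsto\cF\otimes\overline\cL.
\]
Two choices differ by an algebraic automorphism $\cF\mapsto\cF(\sum j_io_i)$, which we call a {\em twist}. On the smooth fibres, $T$ and the twists are translations. So they act trivially on each summand of (\ref{eq;support}). In particular $T^\ast$ is unipotent, and
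\begin{equation}
\label{eq;N}
N:=\log T^\ast\quad\text{satisfies}\quad NP_k\subset P_{k-1}.
\end{equation}

\subsection{The symplectic form}

By Proposition \ref{prop;strata} and duality, $H:=H^\ast(X_s,\C)$ is of Hodge--Tate type. So $H=\bigoplus H_j$ with $H_j:=F^j\cap W_{2j}$, and this is a grading of the ring. We have $H^2=H^2_1\oplus H^2_2$ and $\Theta\in H_1^2$. Recall that, for a smooth variety, $F^2H^2$ is the space of logarithmic $2$-forms \cite{De1}. In particular, such a form is determined by its class.

Let $\mathcal C$ be the variety of the pairs $(f,p)$, where $p\in(\C^\ast)^2$ is a smooth point of $C_f$. Consider the maps from its fibre powers over $B$,
\[
\Ab_j:\mathcal C^j_B\longrightarrow X_s,\qquad(f,p_1,\dots,p_j)\longmapsto\mathcal O_{C_f}\bigl(p_1+\dots+p_j+(d_0-j)o\bigr).
\]

\begin{prop}
\label{prop;sigma}
The space $H^2_2$ is spanned by a symplectic form $\sigma$ with $\Ab_j^\ast\sigma=\sum_ap_a^\ast\Omega$ for all $j\geq 1$. Moreover $N\Theta\equiv\pm\sigma$ modulo $H^2_1$.
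\end{prop}
\pf
Adding a point $p$ to a divisor multiplies $\det R\Gamma(\cF\otimes\overline\cL)\otimes\det R\Gamma(\cF)^{-1}$ by the fibre $\cL_p$. Line bundles from $B$ have trivial Chern class. Hence
\[
\Ab_j^\ast(N\Theta)=\Ab_j^\ast(T^\ast\Theta-\Theta)=-\sum\nolimits_ap_a^\ast c_1(\cL).
\]
Let $\sigma$ be the component of $N\Theta$ in $H^2_2$, with the appropriate sign. Then $\Ab_j^\ast\sigma=\sum p_a^\ast\Omega$ holds for the classes, and hence for the forms.

Let $Z\subset\mathcal C^g_B$ be the open set where the $g\times g$ matrix of the interior monomials of $\Delta$, evaluated at $p_1,\dots,p_g$, is invertible. There $f$ is determined by the points, so $Z$ is an open subset of $(\C^\ast)^{2g}$. Hence $\sigma^g$ does not vanish on $\Ab_g(Z)$. No non-zero combination of interior monomials is divisible by $f$, so $\Ab_g(Z)$ meets every fibre of $\pi$. On a smooth fibre, $\sigma^g$ is a section of a trivial line bundle, so it vanishes nowhere. Thus a component of the zero divisor of $\sigma^g$ would lie over a proper closed subset of $B$. It would be a union of fibres, which is impossible. So $\sigma$ is symplectic.

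Let $\sigma'\in H^2_2$. It restricts to zero on the smooth fibres, since their second cohomology has weight $2$. Up to a subset of codimension at least two, $\mathcal C$ is a bundle of affine spaces over $(\C^\ast)^2$. So, after subtracting a multiple of $\sigma$, we may assume $\Ab_1^\ast\sigma'=0$. The contraction of $\sigma'$ with a tangent vector of $B$ is a holomorphic $1$-form on a smooth fibre. Its pull back to the curve vanishes, so it is zero. Hence $\sigma'$ is generically pulled back from $B$. It is then the pull back of its restriction to the section $f\mapsto\mathcal O(d_0o)$. This restriction is a logarithmic form on an affine space, so $\sigma'=0$.
\qed

Let $\sff:H^2\to\C$ be the linear form with kernel $H_1^2=W_2H^2$ and $\sff(\sigma)=1$. Set $\sfp:=-\sff\circ N$. Then $\sfp(\Theta)=\pm1$. A twist acts trivially on $P_1H^2$, which contains $\sigma$, and it preserves $W$ and commutes with $T$. So it preserves $\sff$ and $\sfp$, and $\sfp$ is independent of the choice of $\overline\cL$. Locally in $s$, the maps $\Ab_1$ and $T$ exist in families. Hence $\sff$ and $\sfp$ are flat on $S_1$.

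\subsection{The curious hard Lefschetz theorem}

\begin{prop}
\label{prop;CHL}
We have $e_\rho+2b_\rho=2g$ for all $\rho$, and $\sigma^k:H_{g-k}\to H_{g+k}$ is bijective for all $k\geq0$.
\end{prop}
\pf
The restriction of $\sigma$ to $X_s^\rho$ is logarithmic. By Proposition \ref{prop;strata}, it is the pull back of an invariant form $\sigma_\rho$ on the torus. The dimension of its kernel is at most the codimension of the stratum. Thus
\[
b_\rho+\operatorname{corank}\sigma_\rho\le2g-e_\rho-b_\rho.
\]
The open stratum shows that the common value of $e_\rho+2b_\rho$ is at least $2g$. So it equals $2g$, and every $\sigma_\rho$ is non-degenerate.

The space $H_c^\ast(X_s^\rho)$ is an exterior algebra on $e_\rho$ generators, up to a shift. Its weights run from $2b_\rho$ to $2b_\rho+2e_\rho$, and their centre is $2g$. By symplectic linear algebra, $\sigma^k$ maps its part of weight $2g-2k$ bijectively to its part of weight $2g+2k$. The five lemma gives the same for $H_c^\ast(X_s)$. We conclude by duality.
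\qed

\section{The Kobayashi--Hitchin correspondence in families}
\label{sec;KH}

\subsection{Statements}

We use the following result.

\begin{thm}[{\cite[\S9.1, \S9.3]{Mo}}]
\label{thm;Mo}
The construction in {\rm\S\ref{ss;two}} is a bijection between the isomorphism classes of monopoles on $M$ with bounded curvature and those of polystable parabolic $q$-difference modules of parabolic degree $0$. The monopole metric satisfies the norm estimate.
\end{thm}

For non-resonant types, the norm estimate has no logarithmic terms. It says that, locally uniformly in $t$, the metric is mutually bounded with one for which a frame compatible with the slopes and the filtration is orthogonal, with norms $|y_\nu|^{-a-\omega t}$. Here $a$ is the weight and $\omega$ is the slope of the vector.

Fix $(\gamma,v)$, and let $u=v-\tau\gamma$ vary with $\tau\in\R$. The monopole $E_i$ is the push-forward of a monopole of rank one on the covering defined by $\Z k_i\gamma+\Z v$. Hence, as in \cite[\S5]{Mo}, $E^\flat$ has an orthogonal mini-holomorphic frame $\boldsymbol e=(e_{i,j})$, $0\le j<k_i$, near $y_\nu=0$, such that
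\[
|e_{i,j}|=|y_\nu|^{-\alpha_i+j/k_i-\omega_it}\,e^{-|u|m_it}.
\]
In this frame $\Phi$ is a monomial matrix $A^\flat$. It defines a type $(\alpha(\tau),c(\tau))$ with $\log|c_i(\tau)|=-|u|k_im_i$. We choose all these data continuously in $\tau$. Endomorphisms near the ends are measured by the metric of $E^\flat$.

We shall see that the modules attached to $\Mon$ have this type. They have parabolic degree $0$, so after reweighting to $\alpha^0$ they all have the same degree. Changing some $\alpha_i$ by $1/k_i$ changes this degree by one. We normalize $\alpha(\tau)$ so that it is $0$. Then $s(\tau):=(q,c(\tau))\in S$, and we obtain
\[
\KH_{\gamma,u}:\Mon\longrightarrow X_{\gamma,u}:=X_{s(\tau)}.
\]
Another normalization changes this map by an algebraic isomorphism, which is a twist if $q=1$.

We say that a sequence in $\Mon$ converges if it is represented by monopoles on one Hermitian bundle, with one identification with $E^\flat$ on the ends, which converge smoothly on compact sets and satisfy the decay estimates uniformly.

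\begin{prop}
\label{prop;KH}
The maps $\KH_{\gamma,u}$ are well defined and bijective. Let $u_j\to u$ and $E_j,E\in\Mon$.
\begin{itemize}
\item[(A)] If $E_j\to E$, then $\KH_{\gamma,u_j}(E_j)\to\KH_{\gamma,u}(E)$ in $X$.
\item[(B)] If $\KH_{\gamma,u_j}(E_j)\to\KH_{\gamma,u}(E)$, then a subsequence of $E_j$ converges to $E$.
\end{itemize}
Consequently, all the $\KH_{\gamma,u}$ induce the same topology on $\Mon$, and they trivialize the family $X$ topologically along the path $s(\tau)$.
\end{prop}

\subsection{From monopoles to modules}
\label{ss;A}

Let us determine the type and prove (A). On a slice $t=t_0$, the Cauchy--Riemann operator in the frame $\boldsymbol e$ is $\overline y_\nu\partial_{\overline y_\nu}+b$, with $b=O(|y_\nu|^\delta)$. For $\mu\notin\Z$, the Cauchy integral gives a right inverse of $\overline y\partial_{\overline y}$ on the functions which are $O(|y|^\mu)$ on a disc. Its norm is independent of the radius. We decrease $\delta$ so that its sum with any difference of weights is not an integer. On a small disc, the contraction principle gives a holomorphic frame $\boldsymbol e\,G$ with $G-1=O(|y_\nu|^\delta)$. It depends continuously on the monopole and on $\tau$.

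Extend this frame by $\partial_t$. The operator $\partial_t$ differs from that of $E^\flat$ by $O(|y_\nu|^\delta)$, and the model norms at $t$ and $t_0$ differ by a factor at most $C|y_\nu|^{-C|t-t_0|}$. So $G-1=O(|y_\nu|^{\delta/2})$ on an interval of fixed length around $t_0$. We cover $[0,1]$ by finitely many such intervals. The transition matrices of the frames are meromorphic and of the form $1+O(|y_\nu|^{\delta/2})$. From the frame at $t=1$ to that at $t=0$, the operator $\Phi$ is $A^\flat(1+O(|y_\nu|^{\delta/2}))$.

Let $\alpha'$ be in a small ball around $\alpha(\tau)$. Assigning the weights $\alpha'$ to the frames, we obtain filtrations $\cP^{t}_\ast(\alpha')$, which agree on the overlaps. If $\alpha'$ is generic, they form a point of $\mathfrak X^{\alpha'}$ with the scalars $c(\tau)$. By Lemma \ref{lem;split}, $\cP^0_\ast(\alpha')$ is good and split by the legs. For non-generic $\alpha'$, each lattice is also a lattice for a nearby generic one, so the same holds. These filtrations depend continuously on $\alpha'$, so they are reweightings of each other. For $\alpha'=\alpha(\tau)$ we obtain the filtration by growth. This determines the type.

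In the situation of (A), one generic $\alpha'$ works for all large $j$, and the frames converge. So the bundles on $\mathbb P^1$, the lattices and the operators $\Phi$ converge. We obtain a convergent sequence in $\mathfrak X^{\alpha'}$, and reweighting gives (A).
\qed

\subsection{From modules to monopoles}

\subsubsection{Initial metrics}

Let $\xi_j\in X_{s(\tau_j)}$ converge to $\xi\in X_{s(\tau)}$. We lift the sequence to a smooth chart of the stack, and reweight to $\alpha(\tau_j)$. Choose frames of the legs whose leading terms are those of the model, and truncate them at a high order. We obtain a convergent sequence of frames near $y_\nu=0$ in which $\Phi=A^\flat(1+B_j)$. The entries of $B_j$ between different legs vanish to high order, and those within a leg have no leading term. So $B_j=O(|y_\nu|^\epsilon)$ for the model norms at all $t\in[-1,2]$.

Consider the mini-holomorphic bundle on $M$ defined by $\xi_j$. Interpolating between $1$ and $(1+B_j)^{-1}$ by a cut-off function of $t$, we identify it smoothly with $E^\flat$ near the ends. Its operators then differ from those of the model by terms which are $O(e^{-\epsilon|r|})$ with all derivatives, uniformly in $j$. For large $j$, we also identify the bundles on the remaining compact part. We obtain one Hermitian bundle $(E,h^\flat)$ with mini-holomorphic structures $\overline\partial_j$, which converge to that of $\xi$ smoothly on compact sets.

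Each $\xi_j$ is irreducible. Its parabolic degree depends only on its type and its degree, so it is $0$. By Theorem \ref{thm;Mo}, there is a monopole metric $h_j$ for $\overline\partial_j$ which is mutually bounded with $h^\flat$. Let $h$ be such a metric for $\xi$.

For any metric $h'$, let $G_j(h')$ be the error term of the Bogomolny equation, as in \cite[\S3.2]{Mo}. Write $h_j=h'K$, and suppose $K\le C$. Let $\cD$ denote the pair $(\nabla,\ad\phi)$ determined by $\overline\partial_j$ and $h'$. Let $\triangle$ be the non-negative Laplacian. The standard identities in \cite[\S3.2]{Mo} give
\begin{equation}
\label{eq;sub}
\triangle\Tr K+C_1^{-1}|\cD K|^2\le C_1|G_j(h')|,\qquad
|\triangle\log\det K|\le C_1|G_j(h')|,
\end{equation}
where $C_1$ depends only on $C$. If also $K^{-1}\le C$, then $\triangle\Tr K^{-1}\le C_1|G_j(h')|$.

\subsubsection{Decay}

\begin{lem}
\label{lem;decay}
Let $h_j=h^\flat K$ with $C^{-1}\le K\le C$. Then all the derivatives of $K$ are bounded. On each end there is a constant $\kappa=\bigoplus\kappa_i\id_{E_i}$ such that $K-\kappa$ and all its derivatives are $O(e^{-\delta|r|})$. The bounds and $\delta>0$ depend on $C$, but not on $j$.
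\end{lem}
\pf
On $M\times\R$, the Bogomolny equation is the Hermitian--Einstein equation, and the curvature of $h^\flat$ is bounded with all derivatives. So the first claim is the interior estimate of Bando and Siu (\cite[Proposition 1]{BS}; see \cite{JW} for a detailed proof). It bounds the derivatives of a Hermitian--Einstein metric on a ball in terms of its $C^0$-distance to a reference metric with such curvature bounds.

Consider the end $r\gg0$, and let $\cD^\flat$ be the derivative of the model. For a positive constant $\kappa$ of the above form, set $\psi_\kappa:=\Tr(\kappa^{-1}K)+\Tr(K^{-1}\kappa)-2n$. Applying (\ref{eq;sub}) with $h'=h^\flat\kappa$, we obtain
\[
\triangle\psi_\kappa+C_2^{-1}|\cD^\flat K|^2\le C_2e^{-\epsilon r},
\]
uniformly for $C^{-1}\le\kappa\le C$. Let $\|\cdot\|_r$ be the $L^2$-norm on the torus at $r$, and set $\mathsf e(r):=\int_r^\infty\|\cD^\flat K\|_{r'}^2\,dr'$. As $\psi_\kappa$ is bounded, integration over $[r,\infty)$ gives
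\[
\mathsf e(r)\le C_3\|K-\kappa\|_r\,\|\cD^\flat K\|_r+C_3e^{-\epsilon r}.
\]
Let $K^\circ(r)$ be the orthogonal projection of $K$ onto the span of the $\id_{E_i}$, on the torus at $r$. Each $E_i$ is irreducible, and $|\phi_i-\phi_{i'}|$ is bounded below for $i\neq i'$ and large $r$. Hence $\|K-K^\circ(r)\|_r\le C_4\|\cD^\flat K\|_r$. Taking $\kappa=K^\circ(r)$, we obtain $\mathsf e\le-C_5\mathsf e'+C_5e^{-\epsilon r}$.

So $\mathsf e$ decays exponentially. Therefore $K^\circ(r)$ converges to some $\kappa$, and $K-\kappa$ decays exponentially in $L^2$. Interpolation with the bounds on the derivatives completes the proof.
\qed

After the gauge transformation $K^{1/2}$, the lemma shows that the monopole attached to $\xi$ belongs to $\Mon$. So $\KH_{\gamma,u}$ is surjective. It is injective by Theorem \ref{thm;Mo}.

\subsubsection{Proof of (B)}

By Lemma \ref{lem;decay} applied to $h$, we have $|G_j(h)|\le\eta_je^{-\delta|r|}$ with $\eta_j\to0$, after decreasing $\delta$. Write $h_j=hK_j$, and rescale $h_j$ so that $\sup\Tr K_j=1$. Integrating (\ref{eq;sub}) over $M$, we obtain $\int_M|\cD K_j|^2\to0$. Hence a subsequence converges locally in $L^2$ to a bounded parallel endomorphism which commutes with the Higgs field. It is a constant $\kappa_0\geq0$, because $\xi$ is irreducible.

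For a suitable $C$, the function $\Tr K_j+C\eta_je^{-\delta|r|}$ is bounded and subharmonic on each end. So $\sup_{|r|\le1}\Tr K_j\to1$. The mean value inequality now gives $\kappa_0>0$. The function $\log\det K_j$ is bounded, and its Laplacian is $O(\eta_je^{-\delta|r|})$. So its oscillation on $M$ is $O(\eta_j)$, and $\det K_j\to\kappa_0^n$ uniformly.

Thus $K_j^{\pm1}$ are uniformly bounded, and Lemma \ref{lem;decay} applies uniformly in $j$. In unitary gauges, the monopoles converge smoothly on compact sets, with uniform decay. This completes the proof of Proposition \ref{prop;KH}.
\qed

\subsection{Change of the cross section}

\begin{lem}
\label{lem;T}
For a positive basis $(\gamma,v)$, we have $\KH_{\gamma+v,v}=T\circ\KH_{\gamma,v}$, for a suitable choice of $\overline\cL$.
\end{lem}
\pf
Both constructions use the flow along $v$ and the same function $y$. So they give the same $c$ and the same spectral curve. On the universal covering, consider the mini-holomorphic sections as functions of $\log y$. The first module consists of the sections invariant under $\gamma^\ast$. The second consists of those invariant under $\gamma^\ast\Phi$, and $\Phi=x$ on the spectral curve. So, on the affine part of the curve, the second sheaf is $\cF\otimes\cL$, where $\cF$ is the first one.

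The first filtration is defined by the growth on the slice $t=0$, and the second by the growth on the slice $t=\theta$. Let $\varsigma$ be a section of $\cF$ near $o_i$ of weight $a$. By the norm estimate, its norm at time $t$ is $O(|y_\nu|^{-a-\omega_it})=O(|y_\nu|^{-a}|x|^t)$, uniformly for bounded $t$. By \S\ref{ss;T}, the norm of $\psi_i\varsigma$ on $t=\theta$ is therefore $O(|y_\nu|^{-a}|z|^{\beta_i})$. Exchanging the roles of the two slices gives the converse.

So multiplication by $\psi_i$ shifts the weights by a constant independent of the monopole. Hence the second sheaf is $\cF\otimes\overline\cL$ on the compact curve, for a fixed extension $\overline\cL$. Its degree is $0$ by our normalization.
\qed

\section{Comparison of the filtrations}
\label{sec;proof}

\subsection{Linear algebra}

Let $H=H^\ast(X_s,\C)=\bigoplus H_j$ with $s\in S_1$. Let $a$ be the operator which is $j-g$ on $H_j$. The filtration $P$ is compatible with this grading.

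\begin{prop}
\label{prop;LA}
Let $N$ and $N'$ be derivations of $H$ which preserve the cohomological degree. Suppose that
\[
NP_k\subset P_{k-1},\qquad N'W_{2k}\subset W_{2k-2},\qquad\sff(NN'\sigma)=1.
\]
Then $e^{N'}P_k=e^NW_{2k}$ for all $k$. Moreover, the conclusions of Theorem {\rm\ref{thm;sl3}} hold for $X_s$.
\end{prop}
\pf
In a finite-dimensional representation of $\mathfrak{sl}_2$, the centralizer of the raising operator has non-negative weights. Hence (\ref{eq;RHL}) and Proposition \ref{prop;CHL} imply the following.
\begin{itemize}
\item[(1)] A derivation which lowers $P$ and kills $\Theta$ is zero.
\item[(2)] A derivation of negative $a$-weight which kills $\sigma$ is zero.
\end{itemize}

{\em Step 1.} Decompose $N=\sum N_j$ by the $a$-weights. Each $N_j$ is a derivation which lowers $P$. Since $H^2=H^2_1\oplus H^2_2$, (1) gives $N=N_0+N_1$. Any product of two such operators kills $H^2$, because $P_2H^2=H^2$ and $P_0H^2=0$. So $[N_0,N_1]=0$ by (1). Similarly, $N'$ has pure weight $-1$ by (2). Set $\eta:=N'\sigma\in H^2_1$. Then
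\[
N'\eta=0,\qquad N_1\eta=\sigma,\qquad N_1\sigma=0.
\]

{\em Step 2.} The derivation $\sfh:=[N_1,N']$ commutes with $a$, and satisfies $\sfh\sigma=\sigma$ and $\sfh\eta=-\eta$. By (2), $[\sfh,N']=-2N'$. Since $\sfh$ lies in the image of $\ad N'$, Morozov's lemma \cite[\S11.2]{Bo} gives an $\mathfrak{sl}_2$-triple $(e,\sfh,N')$. The difference $N_1-e$ commutes with $N'$, so its $\sfh$-weights are non-positive. Therefore $e$ is the component of $N_1$ of $\sfh$-weight $2$. It is a derivation of $a$-weight $1$, with $e\eta=\sigma$ and $e\sigma=0$.

The ring automorphism
\[
w:=\exp(e)\exp(-N')\exp(e)=\exp(-N')\exp(e)\exp(-N')
\]
satisfies $w\sigma=-\eta$ and $waw^{-1}=a-\sfh=:b$. So $\eta^k$ maps the eigenspace $\{b=-k\}$ bijectively onto $\{b=k\}$, and it raises $a$ by $k$. Hence the joint spectrum of $(a,b)$, with multiplicities, is invariant under $(a,b)\mapsto(a-b,-b)$. In particular, $\sfh=a-b$ has the same spectrum as $a$.

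{\em Step 3.} Choose a splitting of $P$ which commutes with $a$. Let $b'$ be the operator which is $k-g$ on the $k$-th summand. The argument of Step 2, applied to (\ref{eq;RHL}), shows that $\sfh':=a-b'$ has the same spectrum as $a$. So $\sfh'$ is conjugate to $\sfh$. Set
\[
G^j:=\{\sfh'\ge j\}=\bigoplus\nolimits_iH_{g+i}\cap P_{g+i-j}.
\]
Then $N_1G^j\subset G^{j+2}$. So $N_1$ is conjugate to an operator whose $\sfh$-weights are at least $2$. Every such operator lies in the closure of the conjugacy class of $e$. On the other hand, $N_1$ lies in the Slodowy slice $e+\ker(\ad N')$. This slice meets that closure only in $e$ \cite[\S3.7]{CG}. Therefore $N_1=e$.

We claim that $G^j=\{\sfh\ge j\}$. Both filtrations have the same dimensions. Let $m$ be the largest eigenvalue of $\sfh$. Then $\operatorname{im}e^m\subset G^m$ and $\ker e^m\supset G^{1-m}$, and both are equalities for dimension reasons. We pass to $G^{1-m}/G^m$ and use induction.

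Reading the claim on each $H_{g+i}$, we obtain $P_{g+k}=\{b\le k\}$. This means that $P_k=wW_{2k}$. Since $N'$ and $N_0$ preserve $W$,
\[
e^{N'}P_k=\exp(N_1)\exp(-N')W_{2k}=\exp(N_1)W_{2k}=e^NW_{2k}.
\]

{\em Step 4.} Let $L$ be the cup product with $\eta$, and complete $(L,b)$ to an $\mathfrak{sl}_2$-triple $(L,b,\Lambda)$. We have $[\sfh,L]=-L$, and so $[\sfh,\Lambda]=\Lambda$. We also have $[b,e]=-e$, $[b,N']=N'$ and $[L,N']=0$. The operator $[e,L]$ is the cup product with $\sigma$, which commutes with $L$. Thus $e$ has $b$-weight $-1$ and is killed by $(\ad L)^2$, whence $[\Lambda,e]=0$.

These are the Chevalley relations of type $A_2$ for the two triples. Since $H$ is finite-dimensional, they define an action of $\mathfrak{sl}_3$. Its Cartan subalgebra is spanned by $a$ and $b$, which split $W$ and $P$. Finally, $w$ preserves the cohomological degree and exchanges $a$ and $b$. This gives the symmetry of the dimensions.
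\qed

\subsection{The two moves}
\label{ss;moves}

By Proposition \ref{prop;KH}, each $X_{\gamma,u}$ is homeomorphic to a smooth variety of dimension $2g$. So its cohomology is dual to its cohomology with compact support, as a mixed Hodge structure. The identifications given by $\KH_{\gamma,u}$ are the parallel transports of the local system in Proposition \ref{prop;strata}. Therefore $W^\gamma$ is independent of $u$, and it has only even weights.

Let $(\gamma,v)$ be a positive basis. We identify $H^\ast(\Mon)$ with $H=H^\ast(X_s)$ by $\KH_{\gamma,v}$, so that $W^\gamma=W$ and $P^v=P$. By Lemma \ref{lem;T} and (\ref{eq;N}),
\begin{equation}
\label{eq;move1}
W^{\gamma+v}=e^NW.
\end{equation}
Now move $u$ from $v$ to $v+\gamma$, and then return to $s$ within $S_1$. This is a loop in $S$ on which $q$ has winding number $-1$. Its monodromy is a ring automorphism of $H$, by Proposition \ref{prop;KH} and Lemma \ref{lem;flat}. It is trivial on $\Gr^W$. So the induced pull back is $e^{N'}$, for a derivation $N'$ which lowers $W$. As $P$ is flat on $S_1$,
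\begin{equation}
\label{eq;move2}
P^{v+\gamma}=e^{N'}P.
\end{equation}

\begin{lem}
\label{lem;one}
We have $\sff(NN'\sigma)=1$.
\end{lem}
\pf
Set $\mathsf c:=\sff(NN'\sigma)$. On $H^2$ we have $N^2=0$ and $N'=\sff(\cdot)\,N'\sigma$, so
\[
\sff\circ e^{-N}=\sff+\sfp,\qquad\sfp\circ e^{-N}=\sfp,\qquad\sff\circ e^{-N'}=\sff,\qquad\sfp\circ e^{-N'}=\sfp+\mathsf c\,\sff.
\]
The forms $\sff$ and $\sfp$ are flat on the connected space $S_1$. So $\mathsf c$ depends only on the winding number of the loop. In particular, it is the same for all positive bases.

Pull back $\sff$ and $\sfp$ to $H^2(\Mon)$ by $\KH_{\gamma,v}$. By the formulas above, the first depends only on $\gamma$ and the second only on $v$. We denote them by $\sff_\gamma$ and $\sfp_v$. For every positive basis,
\[
\sff_{\gamma+v}=\sff_\gamma+\sfp_v,\qquad\sfp_{v+\gamma}=\sfp_v+\mathsf c\,\sff_\gamma.
\]
We compute $\sff_v$ in two ways. The basis $(\gamma,v-\gamma)$ gives
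\[
\sff_v=\sff_\gamma+\sfp_{v-\gamma}=(1-\mathsf c)\sff_\gamma+\sfp_v.
\]
The basis $(\gamma+v,-\gamma)$ gives
\[
\sff_v=\sff_{\gamma+v}+\sfp_{-\gamma}=(1-\mathsf c)\sff_{\gamma+v}+\sfp_v.
\]
Subtracting, we obtain $(1-\mathsf c)\sfp_v=0$. Since $\sfp(\Theta)=\pm1$, we conclude that $\mathsf c=1$.
\qed

\subsection{Proof of Theorem \ref{thm;main} and Theorem \ref{thm;sl3}}

The first sentence of Theorem \ref{thm;main} was proved in Proposition \ref{prop;KH} and \S\ref{ss;moves}. By Lemma \ref{lem;one}, Proposition \ref{prop;LA} applies to $N$ and $N'$. It gives Theorem \ref{thm;sl3}. Together with (\ref{eq;move1}) and (\ref{eq;move2}), it also gives
\[
P^{\gamma+v}_k=e^{N'}P_k=e^NW_{2k}=W^{\gamma+v}_{2k}.
\]
Every primitive element of $\Gamma$ is of the form $\gamma+v$ for a positive basis $(\gamma,v)$. This proves Theorem \ref{thm;main}.
\qed

\subsection{A consequence}

The Gopakumar--Vafa numbers $n_j$ of the family of spectral curves are defined, up to sign conventions, by
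\[
\sum_{d,k}(-1)^d\dim\Gr^P_kH^d(X_s)\,z^{k-g}=\sum_jn_j\,(z^{1/2}-z^{-1/2})^{2j}.
\]
They have the following combinatorial description (compare \cite{GHZ}).

\begin{cor}
The number $n_j$ equals the number of the strata $\rho$ with $e_\rho=2j$. In particular, $n_j\geq0$.
\end{cor}
\pf
By Theorem \ref{thm;sl3}, we may replace $\Gr^P_k$ by $\Gr^W_{2k}$. By duality and the stratification, the left hand side is then $\sum_\rho z^{g-b_\rho}(z^{-1}-1)^{e_\rho}$. It remains to use $e_\rho+2b_\rho=2g$.
\qed

\end{document}
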